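\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\oo}{\otimes}
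\newcommand{\lra}{\longrightarrow}
\newcommand{\defi}[1]{{\bf\upshape\sffamily #1}}

\begin{document}

\title[Betti tables of $\sym_n$-invariant ideals]{Line segments and universality\\ in Betti tables of $\sym_n$-invariant ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\kk$ be a field of characteristic zero, and let $I_n\subset\kk[x_1,\dots,x_n]$ be generated by the $\sym_n$-orbits of a fixed list of homogeneous polynomials. We describe the whole Betti table of $I_n$ as $n$ grows. Up to a bounded error, its non-zero entries trace out a family of polygonal paths which is independent of $n$. Each path has a bounded number of edges, all of integer slope, and each non-zero entry in column $i$ equals $\binom ni$ up to a polynomial factor. This extends Murai's theorem on monomial ideals to arbitrary ideals. We then show that, unlike for monomial ideals, the family of paths can encode the solutions of any exponential Diophantine equation. As a result, the rescaled Betti tables of a single chain $(I_n)$ can have uncountably many limit shapes, and the lowest slope in the table cannot be computed from the generators.
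\end{abstract}

\maketitle

\section{Introduction}

Let $R_n=\kk[x_1,\dots,x_n]$, where $\kk$ is a field of characteristic zero. Given non-zero homogeneous polynomials $f_1,\dots,f_r\in R_{n_0}$ of positive degree, we consider the ideals
\begin{equation}\label{eq:chain}
I_n=(\sigma(f_k)\mid 1\le k\le r,\ \sigma\in\sym_n)\subset R_n\quad\text{for }n\ge n_0,
\end{equation}
and we call $(I_n)$ a \defi{symmetric chain}. By Cohen's theorem \cite{Coh}, every $\sym_\infty$-invariant ideal of $\kk[x_1,x_2,\dots]$ is generated by finitely many orbits. One would like to know what this finiteness implies for the graded Betti numbers
\[\beta_{i,j}(R_n/I_n)=\dim_\kk\Tor_i^{R_n}(R_n/I_n,\kk)_j.\]

When the $f_k$ are monomials there is a complete answer. Murai \cite[Theorem~1.1]{Mu} showed that the non-zero positions in the Betti table consist of a fixed finite set and finitely many line segments of integer slope, which grow with $n$. Murai and Raicu \cite{MR} computed the $\sym_n$-modules along these segments in terms of hook partitions, and they singled out the problem of finding a uniform behavior for the Betti numbers when the $f_k$ are arbitrary. In this paper we give a solution to this problem. We prove that integer slopes and hooks govern every symmetric chain. We also prove that the finiteness of the set of segments fails in a very strong way.

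Our statements require a few definitions. We write
\[\mc B_n=\{(i,j)\in\ZZ^2\mid \beta_{i,j}(R_n/I_n)\ne0\}.\]
In these coordinates, the rows of the usual Betti table are the lines of slope $1$. We let $d\ge1$ be the largest integer such that
\begin{equation}\label{eq:def-d}
f_1,\dots,f_r\in(x_1^d,\dots,x_{n_0}^d).
\end{equation}
A \defi{path} is the graph of a continuous function on $[0,\infty)$ which vanishes at $0$ and is made of at most $2d$ linear pieces, with slopes in $\{1,\dots,d\}$.

\begin{theorem}\label{thm:main}
For every symmetric chain there exist a family $\Pi$ of paths, an integer $1\le a\le d$, and a constant $C$, such that the following hold for all $n\ge C$.
\begin{itemize}
\item[(i)] Every point of $\mc B_n$ is within distance $C$ of a path in $\Pi$. Conversely, every point $(x,y)$ with $x\le n$ on a path in $\Pi$ is within distance $C$ of $\mc B_n$.
\item[(ii)] If $C\le i\le n-C$, then the least and the greatest $j$ with $(i,j)\in\mc B_n$ differ by at most $C$ from $ai$ and $di$ respectively.
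\item[(iii)] If $(i,j)\in\mc B_n$ then
\[n^{-C}\binom ni\le\beta_{i,j}(R_n/I_n)\le n^{C}\binom ni.\]
If the Specht module $S^\mu$ occurs in $\Tor_i(R_n/I_n,\kk)$, then the number of rows of $\mu$ is within $C$ of $i$, and $\mu$ has at most $C$ boxes outside its first row and column.
\end{itemize}
\end{theorem}

Some error term is needed, since the exact form of Murai's theorem already fails for a chain of Gorenstein ideals \cite[\S5]{Mu}. It is also easy to see that $\Pi$ may have to be infinite.

\begin{example}
The orbit of $x_1x_2(x_1-x_2)$ generates the ideal of maximal minors of the $2\times n$ matrix with columns $(x_k,x_k^2)$. The Eagon--Northcott complex gives $\beta_{i,j}(R_n/I_n)=\binom n{i+1}$ for $i\ge1$ and $i+2\le j\le 2i+1$, and the only other non-zero Betti number is $\beta_{0,0}$. Here $a=1$ and $d=2$, and we can take for $\Pi$ all the paths which start with slope $2$ and then continue with slope $1$.
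\end{example}

A \defi{limit shape} of the chain is a limit, in the Hausdorff metric, of a subsequence of the sets $\frac1n\mc B_n$. We will see in Corollary~\ref{cor:holes} that the holes in a limit shape are always convex polygons whose sides have integer slopes. In the example above the limit shape is a triangle, and for monomial ideals it is a finite union of segments. This suggests that every chain has a unique limit shape, and that it is polyhedral. Our second theorem shows that this is far from true.

We write $\NN=\ZZ_{\ge0}$, and $|u|=u_1+\dots+u_m$ for $u\in\ZZ^m$. An \defi{exponential set} is a set of the form
\[K(p)=\{|u| : u\in\NN^m,\ p(u)=0\},\quad\text{where }p\in\QQ[u_1,\dots,u_m,2^{u_1},\dots,2^{u_m}].\]
The squares, the powers of $2$, and the composite numbers are all exponential sets.

\begin{theorem}\label{thm:universal}
Let $K_1,\dots,K_s$ be exponential sets, and let $E>s$ be an integer. There exist a symmetric chain defined over $\QQ$, non-empty finite sets $F_1,\dots,F_s\subset\ZZ$, and a constant $C$, such that for $C\le i\le n-C$ and $j<Ei$ we have
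\[\beta_{i,j}(R_n/I_n)\ne0\quad\Longleftrightarrow\quad j-bi\in K_b+F_b\ \text{ for some }1\le b\le s.\]
The set $F_1$ consists of two consecutive integers.
\end{theorem}

For instance, there exist a chain and an integer $\delta$ for which the non-zero rows of the Betti table in the region $j<2i$ are exactly those of index $2^k+\delta$ and $2^k+\delta+1$, for $k\ge0$. The rescaled tables of this chain do not converge. Other choices of $K_1$ give the following.

\begin{corollary}\label{cor:wild}
\begin{itemize}
\item[(i)] There is one symmetric chain with the following property. For every closed set $Z\subseteq[0,1]$ containing $0$, some limit shape of the chain meets the triangle $\{x\le y<2x,\ x\le1\}$ in exactly the points with $y-x\in Z$.
\item[(ii)] No algorithm computes the integer $a$ in Theorem~\ref{thm:main} from polynomials $f_1,\dots,f_r$ with rational coefficients.
\end{itemize}
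\end{corollary}

The two boundaries of the table therefore behave very differently, since the slope $d$ of the other boundary can be read off from \eqref{eq:def-d}.

These results belong to the study of asymptotic invariants of symmetric chains, which is surveyed in \cite{JLR}. Nagel and R\"omer \cite[Theorem~7.7]{NR} proved that each fixed column of $\mc B_n$ stabilizes. This gives no information when $i$ grows with $n$, which is the range that concerns us. Linear bounds for the regularity and projective dimension of $I_n$ are given in \cite{LNNR-reg,LNNR-codim}, and exact formulas in the monomial case are in \cite{Mu,Ra}. Outside the monomial case, whole tables are known for special families, such as the chains generated by general forms \cite{SeSe}.

Our proof of Theorem~\ref{thm:main} uses a version of the functors $\Phi_s$ introduced by Nagpal, Snowden and Yu \cite{NSY} in their study of symmetric modules over $\kk[x_1,x_2,\dots]/(x_k^{s+1})$. We apply them to produce test objects for an arbitrary chain. Taking $\Ext$ into these objects yields a sequence of tables $\Sigma_1,\dots,\Sigma_{d+1}$, of which the first is the Betti table and the last is empty. The key fact is that, away from $\Sigma_{b+1}$, the table $\Sigma_b$ is invariant under translation by $(1,b)$. For Theorem~\ref{thm:universal} we construct modules whose syzygies compute the kernel of a prescribed differential-difference operator, and we then give a general method for passing from modules to ideals.

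\medskip

\noindent{\bf Organization.} Section~\ref{sec:prelim} collects background on partitions, FI-modules and symmetric modules. Section~\ref{sec:resolutions} restricts the partitions that can appear in the resolution of a symmetric module, and Section~\ref{sec:main} uses this to prove Theorem~\ref{thm:main}. The passage from modules to ideals is the subject of Section~\ref{sec:ideals}. Theorem~\ref{thm:universal} and Corollary~\ref{cor:wild} are proved in Section~\ref{sec:universal}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Partitions}
We write $\ell(\lambda)$ for the number of rows of a partition $\lambda$. The \defi{excess} $\ex(\lambda)=|\lambda|-\ell(\lambda)$ counts the boxes outside the first column, so $\lambda\subseteq\nu$ implies $\ex(\lambda)\le\ex(\nu)$. If $\ell(\lambda)>\ex(\lambda)$ then the last row of $\lambda$ has length $1$. We write $\lambda^+$ for the partition obtained by adding a box to the first column of $\lambda$, and $\bar\lambda$ for the one obtained by deleting the first row.

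\subsection{FI-modules}
An \defi{FI-module} is a functor $S\mapsto V_S$ from finite sets and injections to $\kk$-vector spaces \cite{CEF}. We abbreviate $V_{[n]}$ by $V_n$, where $[n]=\{1,\dots,n\}$. The simple FI-module $L_\lambda$ has value $S^\lambda$ on sets of size $|\lambda|$, and is zero elsewhere. Its projective cover $P_\lambda$ is multiplicity-free, and its constituents are the $L_\nu$ with $\nu/\lambda$ a horizontal strip. The submodule of $P_\lambda$ generated by $S^\nu$ contains $S^\rho\subseteq P_\lambda$ if and only if $\nu\subseteq\rho$ \cite[Proposition~1.3.3]{SS}.

We let $E_\lambda$ be the quotient of $P_\lambda$ with constituents $L_\lambda$ and $L_{\lambda^+}$. We let $J_\mu$ be the quotient of $P_{\bar\mu}$ by the span of the constituents $L_\nu$ with $\nu_1>\mu_1$.

\begin{lemma}\label{lem:FI}
\begin{itemize}
\item[(i)] The constituents $L_\nu$ of $J_\mu$ satisfy $\bar\mu\subseteq\nu\subseteq\mu$. If $|\mu|=n$ then $\Hom(V,J_\mu)\cong\Hom_{\sym_n}(V_n,S^\mu)$, naturally in $V$.
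\item[(ii)] Suppose that the last row of $\lambda$ has length $1$, and let $V$ be either $P_\lambda$, or $J_\mu$ with $\bar\mu=\lambda$. The constituents of excess $\ge k$ span a submodule $V^k$, and $V^k/V^{k+1}\cong\bigoplus E_\rho$, where the sum is over the constituents $L_\rho$ of $V$ with $\ell(\rho)=\ell(\lambda)$ and $\ex(\rho)=k$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The constituents of $J_\mu$ are given by the conditions $\mu_1\ge\nu_1\ge\mu_2\ge\nu_2\ge\cdots$. It follows that $J_\mu$ has socle $L_\mu$, so it embeds in the injective hull of $L_\mu$. This hull represents the functor $V\mapsto\Hom_{\sym_n}(V_n,S^\mu)$, and its value on $[m]$ is the space of $\sym_{n-m}$-invariants in $S^\mu$. By Pieri's rule it has the same constituents as $J_\mu$.

(ii) Under our hypothesis the constituents of $V$ come in pairs $L_\rho,L_{\rho^+}$ with $\ell(\rho)=\ell(\lambda)$. The only containments among partitions of equal excess in this list are $\rho\subset\rho^+$. Each pair therefore spans a summand of $V^k/V^{k+1}$ which is generated by $S^\rho$. This summand is a quotient of $P_\rho$, so it is $E_\rho$.
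\end{proof}

\subsection{Symmetric modules}
For a finite set $S$ we let $R_S=\kk[x_s\mid s\in S]$. The letter $\Lambda$ will denote a finitely generated commutative $\NN$-graded algebra with $\Lambda_0=\kk$. A \defi{symmetric $\Lambda$-module} is a graded FI-module over the FI-algebra $S\mapsto\Lambda\oo R_S$. It consists of graded $(\Lambda\oo R_S)$-modules $M_S$, together with functorial, degree-preserving, semilinear maps $M_S\to M_T$ for all injections $S\to T$. We omit $\Lambda$ when $\Lambda=\kk$.

Elements of $M_S$ are said to have \defi{width} $|S|$. We use the same symbol for an element of $M_S$ and for its image in $M_{S\sqcup Y}$. Finitely generated symmetric $\Lambda$-modules are Noetherian \cite[Theorem~6.15]{NR}. For a finite set $Y$, the \defi{shift} $(\Sh_YM)_S=M_{S\sqcup Y}$ is an exact functor.

Every symmetric module is a quotient of a direct sum of the projectives $S\mapsto R_S(-j)\oo(P_\lambda)_S$. Let $H_0(M)_T$ be the quotient of $M_T$ by the $R_T$-submodule generated by the $x_tM_T$ for $t\in T$, and by the images of the $M_S$ for $S\subsetneq T$. We write $H_i$ for the left derived functors of $H_0$. They commute with filtered colimits. We always compute them over $\kk$, ignoring any action of $\Lambda$.

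If $W$ is a graded $\sym_m$-equivariant $R_m$-module, we obtain modules $W_S$ for $|S|=m$ by transport of structure, and we set
\[\mathbf I(W)_T=\bigoplus_{S\subseteq T,\ |S|=m}W_S\oo R_{T\setminus S}.\]
The functor $\mathbf I$ is exact and sends equivariant free modules to projectives. Therefore
\begin{equation}\label{eq:H-induced}
H_i(\mathbf I(W))=\Tor_i^{R_m}(W,\kk),\quad\text{concentrated in width }m.
\end{equation}

\subsection{Vandermonde determinants}
We write $\Delta(Y)$ for the Vandermonde determinant in the variables $x_y$, $y\in Y$, with $\Delta(\varnothing)=1$. If $|Y|=e$ and $u_0,\dots,u_{e-1}$ are elements of an $R_Y$-module, then Cramer's rule gives
\begin{equation}\label{eq:cramer}
\sum_{k=0}^{e-1}x_y^ku_k=0\ \text{ for all }y\in Y\quad\Longrightarrow\quad\Delta(Y)u_k=0\ \text{ for all }k.
\end{equation}
We let $\mf d_e(T)\subset R_T$ be the ideal generated by the $\Delta(Y)$ with $Y\subseteq T$ and $|Y|=e+1$. By a theorem of Kleitman and Lov\'asz (see \cite{Lo} or \cite[Theorem~1.1]{WY}), it is the ideal of all polynomials which vanish at the points with at most $e$ distinct coordinates.

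\section{Resolutions of symmetric modules}\label{sec:resolutions}

In this section we show that the $i$-th syzygies of a symmetric module involve only partitions that are close to a column of length $i$. We call a symmetric module $M$ \defi{narrow} if there is an integer $c\ge1$ such that the multiplicity of $S^\lambda$ in $H_i(M)_j$ is always at most $c(1+|j|)^c$, and is zero unless
\begin{equation}\label{eq:narrow}
i-c\le\ell(\lambda)\le|\lambda|\le i+c.
\end{equation}
If two terms of a short exact sequence are narrow, then so is the third. If $M$ has an exhaustive filtration $0=F_0\subseteq F_1\subseteq\cdots$ and $\bigoplus_qF_q/F_{q-1}$ is narrow, then so is $M$.

\begin{proposition}\label{prop:narrow}
Every finitely generated symmetric $\Lambda$-module is narrow.
\end{proposition}

The proof lowers the width of the generators by shifting, as is customary for FI-modules \cite{Na}. It measures the resulting error with Vandermonde determinants, in the spirit of \cite{NS}. We say that $u\in M_S$ is \defi{$e$-null} if for some $q$ we have
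\begin{equation}\label{eq:null}
\Delta(Y_1)\cdots\Delta(Y_q)\,u=0\ \text{ in }M_{S\sqcup Y_1\sqcup\dots\sqcup Y_q},\quad\text{where }|Y_1|=\dots=|Y_q|=e.
\end{equation}
A module is $e$-null if all of its elements are. We let $\mathrm N(e)$ be the assertion that, for every $\Lambda$, all finitely generated $e$-null symmetric $\Lambda$-modules are narrow. Since a $0$-null module is zero, $\mathrm N(0)$ holds.

\begin{lemma}\label{lem:g}
Let $g\in\Lambda[x]$ be homogeneous. Assume either that $g$ is monic of degree $e$ in $x$ and $\mathrm N(e)$ holds, or that $g=0$ and $\mathrm N(e)$ holds for all $e$. If $M$ is a finitely generated symmetric $\Lambda$-module such that
\begin{equation}\label{eq:g}
g(x_y)u=0\ \text{ in }M_{S\sqcup\{y\}}\quad\text{for all }S\text{ and all }u\in M_S,
\end{equation}
then $M$ is narrow.
\end{lemma}

\begin{proof}
For a finitely generated graded $\sym_m$-equivariant $(\Lambda\oo R_m)$-module $W$, we set
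\[\mathbf S(W)_T=\bigoplus_{S\subseteq T,\ |S|=m}(W_S\oo R_{T\setminus S})\big/\big(g(x_t)\mid t\in T\setminus S\big).\]
Each element of $\mathbf S(W)_T$ has a unique expression $\sum_{S,\alpha}w_{S,\alpha}x^\alpha$, where $w_{S,\alpha}\in W_S$ and $x^\alpha\in R_{T\setminus S}$ is a monomial, with all exponents $<e$ if $g\ne0$. We call the $w_{S,\alpha}$ its coefficients.

We first check that $\mathbf S(W)$ is narrow. For $g=0$ this follows from \eqref{eq:H-induced}, because the Hilbert function of $W$ has polynomial growth. Otherwise, the Koszul complexes on the $g(x_t)$ give a resolution of $\mathbf S(W)$ whose $l$-th term is
\[\mathbf I\Big(\Ind_{\sym_m\times\sym_l}^{\sym_{m+l}}\big(W\boxtimes(R_l\oo S^{(1^l)})\big)\Big)(-el).\]
By \eqref{eq:H-induced}, each constituent of $H_i(\mathbf S(W))_j$ comes from the induction of
\[\Tor_{i-l}^{R_m}(W,\kk)_{j-el}\boxtimes S^{(1^l)}\quad\text{for some }i-m\le l\le i.\]
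Pieri's rule now gives \eqref{eq:narrow} and the polynomial bound.

We now suppose that $M$ is generated in widths $\le m$, and use induction on $m$, the case $m=-1$ being trivial. After factoring out the submodule generated in smaller widths, we may assume that $W=M_m$ generates $M$. By \eqref{eq:g} we have $M=\mathbf S(W)/K$ for some submodule $K$. Let $W'\subseteq W$ be the equivariant submodule generated by the coefficients of all the elements of $K$. We get an exact sequence
\[0\lra N\lra M\lra\mathbf S(W/W')\lra0,\quad\text{where }N=\mathbf S(W')/K,\]
so it suffices to show that $N$ is narrow.

Choose finitely many elements of $K$ whose coefficients generate $W'$ up to symmetry. If $g=0$, let $e$ exceed all the exponents in these elements. Let $Y$ be a disjoint union of a large number of blocks of size $e$, and let $\Delta_Y$ be the product of their Vandermonde determinants. We write $N^Y$ for the submodule of $\Sh_YN$ generated by its elements of width $<m$. We claim that the map
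\[\phi:N\lra\Sh_YN,\qquad u\mapsto\Delta_Yu,\]
takes values in $N^Y$.

Indeed, let $\sum w_{S',\alpha}x^\alpha\in K_T$ be one of the chosen elements, and fix $S\subseteq T$ of size $m$. Assign a different block $Y_t$ to each $t\in T\setminus S$, and pick $y_t\in Y_t$. We apply the injection $T\to S\sqcup Y$ which fixes $S$ and sends $t$ to $y_t$. Every $S'\ne S$ goes to a set having fewer than $m$ elements in $S$, so its terms land in $N^Y$. Hence
\[\sum_\alpha w_{S,\alpha}\prod_{t\in T\setminus S}x_{y_t}^{\alpha_t}\in (N^Y)_S\quad\text{for all choices of }y_t\in Y_t.\]
Since $N^Y$ is stable under $R_Y$, we can apply \eqref{eq:cramer} once for each $t$ to get $\Delta_Yw_{S,\alpha}\in(N^Y)_S$. These coefficients generate $N$, which proves the claim.

The image of $\phi$ lies in a symmetric $\Lambda$-submodule $N'\subseteq N^Y$ with finitely many generators, all of width $<m$. Both $N'$ and $N'/\phi(N)$ satisfy \eqref{eq:g}, so they are narrow by induction, and hence so is $\phi(N)$. The kernel of $\phi$ is finitely generated and $e$-null, so it is narrow as well. It follows that $N$ is narrow.
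\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:narrow}]
By Lemma~\ref{lem:g} with $g=0$, it is enough to prove that $\mathrm N(e)$ implies $\mathrm N(e+1)$. A finitely generated $(e+1)$-null module $M$ has a finite filtration according to the number of factors needed in \eqref{eq:null}. We may therefore assume that
\begin{equation}\label{eq:one-factor}
\Delta(Y)u=0\ \text{ in }M_{S\sqcup Y}\quad\text{whenever }u\in M_S\text{ and }|Y|=e+1.
\end{equation}
Let $O=\kk[g_0,\dots,g_{e-1}]$ with $\deg g_k=e-k$, and let $g(x)=x^e+\sum_{k<e}g_kx^k$. Let $M'$ be the quotient of $O\oo M$ by the relations \eqref{eq:g}. It is a finitely generated symmetric $(\Lambda\oo O)$-module, so it is narrow by Lemma~\ref{lem:g}. We show that the kernel and the cokernel of $M\to M'$ are narrow. For $|Y|=e$ we define $\Delta_k(Y)\in R_Y$ by
\[\sum_{k=0}^e\Delta_k(Y)x^k=\Delta(Y)\prod_{y\in Y}(x-x_y).\]

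\noindent{\bf Step 1.} Suppose that $u\in M_S$ is in the kernel. In $O\oo M_S$ we can write $u=\sum_\nu\phi_\nu\, g(x_{s_\nu})u_\nu$, where $\phi_\nu\in O\oo R_S$, $s_\nu\in S$, and $u_\nu$ comes from $M_{S\setminus\{s_\nu\}}$. We homogenize this identity in the variables $g_k$ using a new variable $g_e$, so that its left side becomes $g_e^qu$ for some $q\ge1$. We then map it to $M_{S\sqcup Y_1\sqcup\dots\sqcup Y_q}$, where $|Y_l|=e$, by the linear substitution
\[g_{k_1}\cdots g_{k_q}\longmapsto\frac1{q!}\sum_{\sigma\in\sym_q}\ \prod_{l=1}^q\Delta_{k_{\sigma(l)}}(Y_l).\]
The left side goes to $\Delta(Y_1)\cdots\Delta(Y_q)u$. The right side goes to a combination of the elements $\Delta(Y_l\sqcup\{s_\nu\})u_\nu$, which vanish by \eqref{eq:one-factor}. The kernel is thus $e$-null, and it is narrow by $\mathrm N(e)$.

\medskip

\noindent{\bf Step 2.} Let $F_q\subseteq M'$ be the image of $O_{\le q}\oo M$, where $O_{\le q}$ is spanned by the products of at most $q$ of the $g_k$. If $|Y|=e$, then $g(x)-\prod_{y\in Y}(x-x_y)$ has degree $<e$ in $x$, and its value at each $x_y$ annihilates the image of $M'_S$ in $M'_{S\sqcup Y}$. By \eqref{eq:cramer} we get $\Delta(Y)g_ku=\Delta_k(Y)u$ for $u\in M'_S$. It follows that $\bigoplus_{q\ge1}F_q/F_{q-1}$ is $e$-null. It is also a finitely generated symmetric $(\Lambda\oo O)$-module, so it is narrow by $\mathrm N(e)$. Hence the cokernel $M'/F_0$ is narrow.
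\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Throughout this section we fix a symmetric chain. We let $M$ be the quotient of the symmetric module $S\mapsto R_S$ by the submodule generated by $f_1,\dots,f_r$, so that $M_n=R_n/I_n$ for $n\ge n_0$. By Proposition~\ref{prop:narrow} the module $M$ is narrow, and we fix a corresponding constant $c$. The notation $O(1)$ refers to bounds which depend only on the chain. For a symmetric module $Q$ we write
\[\mc E^i_j(Q)=\Ext^i(M,Q(-j)),\]
where $\Ext$ is taken in the category of symmetric modules and degree-preserving maps. It can be computed from a resolution of $M$ by finitely generated projectives.

\subsection{Test modules}
Let $B_b=\kk[x]/(x^b)$. Following \cite{NSY}, we attach to an FI-module $V$ and an integer $b\ge1$ the symmetric module
\[\Phi_b(V)_T=\bigoplus_{S\subseteq T}V_S\oo B_b^{\oo(T\setminus S)},\quad\text{with }V_S\text{ placed in degree }b|S|.\]
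On the summand indexed by $S$, the variable $x_t$ acts by zero if $t\in S$. If $t\notin S$ then it acts by multiplication, except that it sends $v\oo x_t^{b-1}\oo w$ to $v\oo w\in V_{S\cup\{t\}}\oo B_b^{\oo(T\setminus(S\cup\{t\}))}$. An inclusion $T\subseteq T'$ acts by inserting $1$ in the new tensor factors. We also let $\Phi_0(V)$ be $V$ itself, placed in degree $0$, with the variables acting by zero. The functors $\Phi_b$ are exact. For $b\ge0$ we define
\[Q_b(\lambda)=\Phi_b(L_\lambda)(b|\lambda|),\qquad Q_b^+(\lambda)=\Phi_b(E_\lambda)(b|\lambda|),\]
and we get exact sequences
\begin{equation}\label{eq:Qplus}
0\lra Q_b(\lambda^+)(-b)\lra Q_b^+(\lambda)\lra Q_b(\lambda)\lra0.
\end{equation}
The space $(P_\lambda)_S$ is the direct sum of the $(L_\lambda)_U$ for $U\subseteq S$. By placing the socle element $x^b\in B_{b+1}$ at the positions in $S\setminus U$, we obtain an isomorphism
\begin{equation}\label{eq:next-level}
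\Phi_b(P_\lambda)(b|\lambda|)\cong Q_{b+1}(\lambda).
\end{equation}

If $V$ is a subquotient of some $P_\lambda$, then
\begin{equation}\label{eq:subadditive}
\dim\mc E^i_j(\Phi_b(V))\le\sum_{L_\nu\text{ a constituent of }V}\dim\mc E^i_j(\Phi_b(L_\nu)).
\end{equation}
This is clear when $V$ has finite length. In general, let $V'\subseteq V$ be the part of width $\ge m$. The module $\Phi_b(V')$ is zero in widths $<m$, so $\mc E^i_j(\Phi_b(V'))=0$ for $m\gg0$. Since $V/V'$ has finite length, \eqref{eq:subadditive} follows.

We can now introduce the main invariants of this section:
\[\gamma_b(\lambda;i,j)=\dim\mc E^i_j(Q_b(\lambda)),\qquad\Sigma_b=\{(i,j)\mid\gamma_b(\lambda;i,j)\ne0\text{ for some }\lambda\}.\]
From \eqref{eq:next-level} and \eqref{eq:subadditive} we get
\begin{equation}\label{eq:gamma-step}
\gamma_{b+1}(\lambda;i,j)\le\sum_{\nu/\lambda\text{ a horizontal strip}}\gamma_b(\nu;\,i,\,j+b|\nu/\lambda|).
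\end{equation}
The number $\gamma_0(\lambda;i,j)$ is the multiplicity of $S^\lambda$ in $H_i(M)_j$. Starting from \eqref{eq:narrow} and using induction on $b$, we find that
\begin{equation}\label{eq:column}
\gamma_b(\lambda;i,j)\ne0\quad\Longrightarrow\quad\ex(\lambda)\le2c\ \text{ and }\ i-c-b\le\ell(\lambda)\le|\lambda|\le i+c.
\end{equation}

\subsection{The tables $\Sigma_b$}
The next result contains all the information we need about these tables.

\begin{proposition}\label{prop:tower}
There is a constant $C_0$ such that the following hold for $0\le b\le d$.
\begin{itemize}
\item[(a)] For each $i$ there are only finitely many $j$ with $(i,j)\in\Sigma_b$.
\item[(b)] If $(i,j)\in\Sigma_{b+1}$ then $(i,j')\in\Sigma_b$ for some $j'$ with $|j-j'|\le C_0$.
\item[(c)] The set $\Sigma_{d+1}$ is empty, and $\Sigma_d$ is infinite.
\item[(d)] Suppose that $i\ge C_0$ and that $(i,j)$ is at distance $>C_0$ from $\Sigma_{b+1}$. For all $\lambda$ we have $\mc E^i_j(Q_b^+(\lambda))=0$ and
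\begin{equation}\label{eq:periodic}
\gamma_b(\lambda;i,j)=\gamma_b(\lambda^+;\,i+1,\,j+b).
\end{equation}
If in addition $(i,j)\in\Sigma_b$, then $\Sigma_b$ contains $(i+1,j+b)$ and $(i-1,j-b)$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) For fixed $i$, only finitely many $\lambda$ are allowed by \eqref{eq:column}. Each $Q_b(\lambda)_T$ is finite dimensional, so a finitely generated projective has non-zero maps to only finitely many twists of $Q_b(\lambda)$.

(b) This follows from \eqref{eq:gamma-step}, since its non-zero terms have $|\nu/\lambda|\le\nu_1\le2c+1$.

(c) By \eqref{eq:def-d}, some $f=f_k$ has a non-zero image in $B_{d+1}^{\oo n_0}$. We regard $f$ as a polynomial in new variables indexed by a set $Y$. Multiplication by $f$ is a natural transformation $\eta$ from the identity to the exact functor $\Sh_Y(-)(\deg f)$, and $\eta_M=0$. Let $Q$ be a twist of $Q_{d+1}(\lambda)$. The summands of $\Sh_YQ$ indexed by sets disjoint from $Y$ form a direct summand $B_{d+1}^{\oo Y}\oo Q$, and $\eta_Q$ is the map $u\mapsto f\oo u$. Thus $\eta_Q$ is split injective. For $\xi\in\Ext^i(M,Q)$ we have $\eta_Q\circ\xi=\Sh_Y(\xi)\circ\eta_M=0$, so $\xi=0$. This shows that $\Sigma_{d+1}=\varnothing$.

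By \eqref{eq:def-d} there is a surjection $M\to Q_d(\varnothing)$, so $\Sigma_d\ne\varnothing$. If $\Sigma_d$ were finite, then by \eqref{eq:column} we could choose a maximal $\lambda$ for which some $\gamma_d(\lambda;i,j)$ is non-zero. Applying \eqref{eq:subadditive} to the kernel of $P_\lambda\to L_\lambda$ would give $\gamma_{d+1}(\lambda;i,j)=\gamma_d(\lambda;i,j)\ne0$, which is impossible.

(d) Suppose that $i$ is large and $\mc E^i_j(Q_b^+(\lambda))\ne0$. By \eqref{eq:Qplus} and \eqref{eq:column}, this non-vanishing forces $\ex(\lambda)\le2c$ and $\ell(\lambda)=i+O(1)$. Consider the partitions $\nu\supseteq\lambda$ with $\ell(\nu)=\ell(\lambda)$ such that
\[\mc E^{i'}_{j'}(Q_b^+(\nu))\ne0\ \text{ for some }i',\quad\text{where }j'=j+b|\nu/\lambda|.\]
They have excess $\le2c$, so we can choose a maximal one. For this $\nu$ we have $i'=i+O(1)$ and $j'=j+O(1)$, and the last row of $\nu$ has length $1$.

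We filter $V=P_\nu$ as in Lemma~\ref{lem:FI}(ii), and apply $\mc E^\bullet_{j'}\big(\Phi_b(-)(b|\nu|)\big)$. The submodule $V^{2c+1}$ gives zero by \eqref{eq:subadditive} and \eqref{eq:column}. The remaining factors $E_\rho$ with $\rho\ne\nu$ give zero by the maximality of $\nu$. Using \eqref{eq:next-level} we conclude that
\[\mc E^{i'}_{j'}(Q_{b+1}(\nu))\cong\mc E^{i'}_{j'}(Q_b^+(\nu))\ne0,\]
so $(i,j)$ is within distance $O(1)$ of $\Sigma_{b+1}$.

If $C_0$ is large enough, the hypothesis of (d) therefore implies that the groups $\mc E(Q_b^+(\lambda))$ vanish for all $\lambda$ at $(i,j)$, $(i+1,j)$, $(i-1,j-b)$ and $(i,j-b)$. The long exact sequence of \eqref{eq:Qplus} gives \eqref{eq:periodic}, as well as $\gamma_b(\lambda;i-1,j-b)=\gamma_b(\lambda^+;i,j)$. For large $i$, every partition allowed by \eqref{eq:column} has the form $\lambda^+$, and the last assertion follows.
\end{proof}

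We next identify $\Sigma_1$ with the Betti table.

\begin{lemma}\label{lem:compare}
Let $\mu$ be a partition of $n\gg0$, and let $m_\mu(i,j)$ be the multiplicity of $S^\mu$ in $\Tor_i(R_n/I_n,\kk)_j$.
\begin{itemize}
\item[(i)] We have $m_\mu(i,j)\le\sum_{\bar\mu\subseteq\nu\subseteq\mu}\gamma_0(\nu;i,j)$. If $\mu_1>2c$ then $m_\mu(i,j)=\gamma_1(\bar\mu;i,j)$.
\item[(ii)] The sets $\mc B_n$ and $\Sigma_1$ agree in the range $i<n-3c$.
\item[(iii)] Every point of $\mc B_n$ is within distance $O(1)$ of $\Sigma_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Evaluating a projective resolution of $M$ on $[n]$ gives a free resolution of $R_n/I_n$. By Lemma~\ref{lem:FI}(i) we get
\[m_\mu(i,j)=\dim\mc E^i_j(\Phi_0(J_\mu)),\]
and the inequality in (i) follows from \eqref{eq:subadditive}. If $\mu_1>2c$, then all the constituents of the kernel of $P_{\bar\mu}\to J_\mu$ have excess $>2c$. We may then replace $\Phi_0(J_\mu)$ by $\Phi_0(P_{\bar\mu})=Q_1(\bar\mu)$, which completes the proof of (i). Together with \eqref{eq:column}, part (i) shows that
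\begin{equation}\label{eq:hook}
m_\mu(i,j)\ne0\quad\Longrightarrow\quad\ex(\bar\mu)\le2c,\quad|\bar\mu|\le i+c,\quad|\ell(\mu)-i|\le c+1.
\end{equation}

(ii) Let $i<n-3c$. If $m_\mu(i,j)\ne0$ then $\mu_1>2c$ by \eqref{eq:hook}, so $(i,j)\in\Sigma_1$. Conversely, if $\gamma_1(\lambda;i,j)\ne0$ then $n-|\lambda|\ge2c+1\ge\lambda_1$, and we can apply (i) to $\mu=(n-|\lambda|,\lambda)$.

(iii) By (ii) we may assume that $i$ is large. If $m_\mu(i,j)\ne0$ then the last row of $\bar\mu$ has length $1$ by \eqref{eq:hook}. Lemma~\ref{lem:FI}(ii) gives some $\rho$ with $\mc E^i_j(Q_0^+(\rho))\ne0$, and we conclude by Proposition~\ref{prop:tower}(d) with $b=0$.
\end{proof}

\subsection{Paths and slopes}
In what follows, (a)--(d) refer to Proposition~\ref{prop:tower}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $1\le b\le d$ and a point $(i,j)\in\Sigma_b$ with $i\ge(d+1)C_0$, we define two walks. If the current point is within distance $C_0$ of $\Sigma_{b+1}$, we jump to a nearest point of $\Sigma_{b+1}$ and increase $b$ by one. Otherwise we move by $(1,b)$ in the \emph{right walk}, and by $(-1,-b)$ in the \emph{left walk}. By (d) such a move stays in $\Sigma_b$, and by (c) each walk makes at most $d-1$ jumps. The right walk goes on forever. We stop the left walk once its first coordinate drops below $C_0$, and by (a) it is then within distance $O(1)$ of the origin. The left walk shows in particular that
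\begin{equation}\label{eq:wedge}
bi-O(1)\le j\le di+O(1)\quad\text{for all }(i,j)\in\Sigma_b.
\end{equation}

(i) For each starting point in $\Sigma_1$, we join the two walks, close up the jumps, and translate the left end to the origin. This moves each point by $O(1)$ and produces a path. We let $\Pi$ be the family of these paths, which is non-empty by (a), (b) and (c). The finitely many points of $\Sigma_1$ with $i<(d+1)C_0$ are within distance $O(1)$ of the origin, and by (b) the walks stay within distance $O(1)$ of $\Sigma_1$. Hence $\Sigma_1$ is at finite Hausdorff distance from the union of the paths in $\Pi$.

The first assertion of (i) now follows from Lemma~\ref{lem:compare}(iii). For the second, we move $(x,y)$ a bounded distance to the left along its path, until it is close to a point of $\Sigma_1$ with $i<n-3c$, and we apply Lemma~\ref{lem:compare}(ii).

(ii) By Lemma~\ref{lem:compare}(ii) it suffices to treat $\Sigma_1$. By (a), (c) and (d), the set $\Sigma_d$ contains the points $(i,di+k)$ for some fixed $k$ and all large $i$. Combined with (b) and \eqref{eq:wedge}, this proves the assertion about the greatest $j$.

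For the least $j$, we show by descending induction on $b$ that there is an integer $b\le a_b\le d$ with
\[\min\{j\mid(i,j)\in\Sigma_b\}=a_bi+O(1)\quad\text{for all large }i.\]
We can take $a_d=d$. Let $b<d$. If $j-a_{b+1}i$ is bounded below on $\Sigma_b$, then $a_b=a_{b+1}$ works by (b). Otherwise we start a right walk at a point of $\Sigma_b$ where $j-a_{b+1}i$ is very negative, noting that $i$ is then large by (a). Since $b<a_{b+1}$, each move decreases this quantity, so the walk never comes near $\Sigma_{b+1}$. It traces out a ray of slope $b$ in $\Sigma_b$, and $a_b=b$ works by \eqref{eq:wedge}. We set $a=a_1$.

(iii) The assertion about $\mu$ is \eqref{eq:hook}. For given $n$ and $i$ it allows only $O(1)$ partitions $\mu$. Their multiplicities are bounded by a fixed power of $n$, by Lemma~\ref{lem:compare}(i), the narrowness of $M$, and the bound $0\le j\le dn+O(1)$.

Removing the $k\le2c$ boxes of $\mu$ outside its first row and column leaves a hook $\mu'$. The branching rule gives $\dim S^{\mu'}\le\dim S^\mu\le n^k\dim S^{\mu'}$. Finally, $\dim S^{\mu'}=\binom{n-k-1}{\ell(\mu)-1}$, and the ratio of this number to $\binom ni$ lies between $n^{-O(1)}$ and $n^{O(1)}$.
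\end{proof}

\begin{remark}
The identity \eqref{eq:periodic} plays the role of the rule in \cite[Theorem~6.2]{MR} for adding a variable. For example, suppose that $C\le i\le n-C$ and $j<2i-C$, with $C$ large. By \eqref{eq:wedge} and Lemma~\ref{lem:compare}, the multiplicity of $S^\mu$ in $\Tor_i(R_n/I_n,\kk)_j$ is equal to that of $S^{\mu^+}$ in $\Tor_{i+1}(R_{n+1}/I_{n+1},\kk)_{j+1}$.
\end{remark}

\begin{corollary}\label{cor:holes}
Let $Z$ be the part of a limit shape which lies in the strip $0<x<1$.
\begin{itemize}
\item[(i)] Every point of $Z$ is the midpoint of a segment in $Z$ with slope in $\{1,\dots,d\}$.
\item[(ii)] Every connected component of the complement of $Z$ in the strip is a convex polygon, possibly unbounded, whose non-vertical sides have slopes in $\{1,\dots,d\}$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) After passing to a subsequence, each $\frac1n\Sigma_b$ converges in the sense of Kuratowski to a closed set $Z_b$. By Lemma~\ref{lem:compare}, the set $Z_1$ agrees with $Z$ in the strip. Since $Z_{d+1}=\varnothing$, each point of $Z$ lies in some $Z_b\setminus Z_{b+1}$. A small disk around this point avoids $\frac1n\Sigma_{b+1}$ for large $n$, so (d) gives a segment of slope $b$ through it in $Z_b$. By (b) we have $Z_b\subseteq Z_1$.

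(ii) Let $T$ be a triangle in the strip with two sides disjoint from $Z$. By (i), no extreme point of the convex hull of $Z\cap T$ is interior to $T$, so $Z\cap T$ is contained in the third side. By (i) again it is both open and closed in that side, hence empty. It follows that each component of the complement is convex. At a boundary point of a component, the segment from (i) spans a supporting line, which gives the assertion about the sides.
\end{proof}

\section{From modules to ideals}\label{sec:ideals}

It is much easier to construct interesting symmetric modules than interesting symmetric chains. In this section we show that below any prescribed slope, nothing is lost by working with modules.

\begin{theorem}\label{thm:embed}
Let $e,E\ge1$, and let $N$ be a finitely generated symmetric module with $\mf d_e(T)N_T=0$ for all $T$. There exist integers $m,\delta\ge0$ and a symmetric chain such that for $n\gg0$ and all $j<Ei$ we have
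\[\beta_{i,j}(R_n/I_n)=\frac{n!}{(n-m)!}\sum_{q=0}^m\binom mq\,\beta_{i-q,\,j-q-\delta}(N_{n-m}).\]
\end{theorem}

The idea is to find polynomials whose orbits have no syzygies that $N$ can detect. We obtain them from configurations of $m$ auxiliary coordinates which remember $e$ given numbers, even after any $e$ of the coordinates are erased.

\begin{proof}
After discarding finitely many widths, we may assume that $N$ is generated by homogeneous elements $u_1,\dots,u_s$ of the same width $w$, with $s\ge1$.

\medskip

\noindent{\bf Step 1.} We work over the field of rational functions $\mathbb K=\kk(y_0,y_1,\dots,y_{w+e})$, and we call $y_{w+1},\dots,y_{w+e}$ the \emph{roots}. Let $m=(w+e+1)(e+2)$, and partition $[m]$ into classes $A_0,\dots,A_{w+e}$ of size $e+2$. We choose distinct prime numbers $c_{\nu,k}$ for $\nu\in[s]$ and $k\in[m]$, and define points $P^\nu\in\mathbb K^{m+w}$ by
\[P^\nu_k=c_{\nu,k}\,y_0^2/y_l\ \text{ for }k\in A_l,\qquad P^\nu_{m+l}=y_l\ \text{ for }1\le l\le w.\]
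A \emph{variant} of $P^\nu$ is a point of $\mathbb K^{m+w}$ whose coordinates are taken from those of $P^\nu$, each used at most once, and from the roots, which may be repeated.

We claim that if $P$ is a variant of $P^{\nu'}$, and every homogeneous polynomial in $R_{m+w}$ which vanishes at $P$ also vanishes at $P^\nu$, then $P=P^\nu$.

The coordinates of $P^\nu$ are distinct, hence so are those of $P$. Thus $P$ uses at most $e$ roots, and it uses at least two coordinates of $P^{\nu'}$ from each class. Suppose that $P_t=P^{\nu'}_k$ and $P_{t'}=P^{\nu'}_{k'}$, with $k\ne k'$ in the same class. The form $c_{\nu',k'}x_t-c_{\nu',k}x_{t'}$ vanishes at $P$, hence at $P^\nu$. Two coordinates of $P^\nu$ are proportional over $\kk$ only if their indices are in the same class, so unique factorization in $\ZZ$ gives $\nu'=\nu$ and $t=k$.

It remains to consider a position $t$ with $P_t=y_l$, where $l\ge1$. We choose $k\in A_0$ and $k'\in A_l$ at which $P$ agrees with $P^\nu$. The form $c_{\nu,k}^2x_tx_{k'}-c_{\nu,k'}x_k^2$ vanishes at $P$, hence at $P^\nu$, and this gives $P^\nu_t=y_l$. The claim is proved.

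There are only finitely many variants. By taking products we get homogeneous polynomials $g_\nu\in R_{m+w}$ such that $g_\nu(P^\nu)\ne0$, while $g_\nu$ vanishes at every other variant of $P^1,\dots,P^s$. We set
\[f_\nu=(x_1\cdots x_{m+w})^Eg_\nu.\]
After multiplying the $g_\nu$ by powers of $x_1$, we may assume that $\delta=\deg f_\nu-\deg u_\nu$ is non-negative and independent of $\nu$. We let $\mf a_T$ and $\mf b_T$ be the ideals of $R_T$ generated by the $\pi(g_\nu)$ and the $\pi(f_\nu)$ respectively, where $\pi$ runs over the injections $[m+w]\to T$.

\medskip

\noindent{\bf Step 2.} We define a symmetric module by
\[\widetilde N_T=\bigoplus_{\iota:[m]\hookrightarrow T}N_{T\setminus\iota[m]}(-\delta),\]
where the variables indexed by $\iota[m]$ act by zero on the summand indexed by $\iota$. It is generated by the elements $\tilde u_\nu\in\widetilde N_{m+w}$, obtained by placing $u_\nu$ on $\{m+1,\dots,m+w\}$ in the summand of the standard inclusion. We claim that $f_\nu\mapsto\tilde u_\nu$ defines a surjection $\mf b\to\widetilde N$.

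Consider a relation $\sum h_{\nu,\pi}\,\pi(f_\nu)=0$ in $R_T$, and fix a pair $(\nu,\pi)$. We evaluate the relation at a point of $\mathbb K^T$ which has $P^\nu$ in the positions given by $\pi$, and arbitrary roots elsewhere. By Step~1, $\pi(f_\nu)$ is the only generator which is non-zero at this point, so $h_{\nu,\pi}$ vanishes there.

We now set $y_0=0$, which sends the first $m$ coordinates of $P^\nu$ to zero. Let $\bar h$ be obtained from $h_{\nu,\pi}$ by setting the variables indexed by $\pi[m]$ to zero. It vanishes whenever the positions $\pi(m+1),\dots,\pi(m+w)$ hold $y_1,\dots,y_w$ and the other positions hold roots. Specializing the $y_l$, we see that $\bar h$ vanishes at all points with at most $e$ distinct coordinates. Thus $\bar h\in\mf d_e(T\setminus\pi[m])$, and $h_{\nu,\pi}\,\pi(\tilde u_\nu)=0$. This proves the claim.

Let $I$ be the kernel of $\mf b\to\widetilde N$. It is finitely generated and contains $x_1f_1$, so the $I_n$ with $n\gg0$ form a symmetric chain. We have exact sequences
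\begin{equation}\label{eq:embed}
0\lra\widetilde N_n\lra R_n/I_n\lra R_n/\mf b_n\lra0.
\end{equation}

\noindent{\bf Step 3.} We show that $\Tor_i(R_n/\mf b_n,\kk)_j=0$ for $j<Ei$. Write $x_S=\prod_{t\in S}x_t$, and let $U_S\subseteq R_{[n]\setminus S}$ be the span of the monomials with all exponents $<E$. Sorting monomials according to the set of variables with exponent $\ge E$ gives decompositions
\[R_n=\bigoplus_{S\subseteq[n]}x_S^ER_S\oo U_S,\qquad\mf b_n=\bigoplus_{S\subseteq[n]}x_S^E\,\mf a_S\oo U_S.\]
The summands with $|S|\ge l$ span an ideal for each $l$. It follows that $R_n/\mf b_n$ has a filtration with factors
\[(R_S/\mf a_S)(-E|S|)\oo B_E^{\oo([n]\setminus S)}.\]
The first tensor factor has $\Tor$ in homological degrees $i_1\le|S|$ and in internal degrees $\ge E|S|\ge Ei_1$. The second has $\Tor_{i_2}$ only in degree $Ei_2$. The vanishing follows from the K\"unneth formula.

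By \eqref{eq:embed} we get $\beta_{i,j}(R_n/I_n)=\beta_{i,j}(\widetilde N_n)$ for $j<Ei$. Applying the K\"unneth formula to the summands of $\widetilde N_n$ gives the expression in the theorem.
\end{proof}

\section{Diophantine equations in Betti tables}\label{sec:universal}

In this section we construct the modules to which Theorem~\ref{thm:embed} will be applied. Their properties are summarized as follows.

\begin{proposition}\label{prop:module}
Let $p\in\QQ[u_1,\dots,u_{r-1},2^{u_1},\dots,2^{u_{r-1}}]$, and let $\kappa(k)$ be the number of $u\in\NN^{r-1}$ with $p(u)=0$ and $|u|=k$. For any integers $b,E\ge1$ there is a finitely generated symmetric module $N$, annihilated by $\mf d_e$ for some $e$, such that for all $n$, all $i\gg0$ and all $j\le Ei$ we have
\[\beta_{i,j}(N_n)=\sum_{\epsilon=0}^1\binom n{i+r+\epsilon}\,\kappa\big(j-b(i+r+\epsilon)-r\big).\]
The lower bound on $i$ does not depend on $n$.
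\end{proposition}

\subsection{Koszul complexes on a product of lines}\label{subsec:koszul}
Let $X=(\mathbb P^1)^r$, with affine coordinates $z_1,\dots,z_r$ to which we assign degree $1$. Let $\mc L(m)$ be the line bundle associated to $m$ times the sum of the divisors $z_l=0$. Its cohomology is concentrated in degrees $0$ and $r$, with monomial bases
\begin{equation}\label{eq:cohomology}
H^0(\mc L(m))=\langle z^v\mid-m\le v_l\le0\text{ for all }l\rangle,\qquad H^r(\mc L(m))=\langle z^v\mid0<v_l<-m\text{ for all }l\rangle.
\end{equation}
We compute it with the \v Cech complex for the $2^r$ standard affine charts. The terms of this complex are spanned by monomials $z^v$, where each $v_l$ is either unrestricted, or required to be $\ge-m$, or required to be $\le0$.

Let $\eta(t)$ be a polynomial of degree $e\ge1$ with $\eta(0)=1$, and let $c\ge e(r+2)$. We set $h(x)=\prod_{l=1}^r\eta(x/z_l)$, which has degree $0$ and is a polynomial in $x$ with coefficients in $H^0(\mc L(e))$. For a finite set $T$ we let $\mc K_\bullet$ be the Koszul complex on the sections $x_t^bh(x_t)$, $t\in T$, twisted by $\mc L(c)$:
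\[\mc K_l=\bigoplus_{S\subseteq T,\ |S|=l}\mc L(c-el)\oo R_T\cdot\varepsilon_S,\qquad\deg\varepsilon_S=b|S|.\]
The section $x^bh(x)$ is a non-zero polynomial on every fiber over $X$, so the map $\mc L(-e)[x]\to\mc O_X[x]$ is injective with flat cokernel. Hence $\mc K_\bullet$ resolves a sheaf $\mc N_T$. The spaces $N(\eta)_T=H^0(X,\mc N_T)$ form a symmetric module. The coefficients of $x^bh(x)$ have no common zero on $X$, so \eqref{eq:cramer} shows that $\mf d_{b+re}$ annihilates $N(\eta)$.

The sheaves $\mc K_l$ with $l\le r+2$ have no higher cohomology, and $\dim X=r$. Breaking $\mc K_\bullet$ into short exact sequences, we deduce that $\mc N_T$ has no higher cohomology, and that
\begin{equation}\label{eq:presentation}
H^0(\mc K_2)\lra H^0(\mc K_1)\lra H^0(\mc K_0)\lra N(\eta)_T\lra0
\end{equation}
is exact. In particular $N(\eta)$ is generated in width $0$ by $H^0(\mc L(c))$.

The total \v Cech complex of $\mc K_\bullet$ is therefore a bounded complex of free $R_T$-modules which is quasi-isomorphic to $N(\eta)_T$. Since $b\ge1$, its Koszul differential vanishes modulo the variables. By \eqref{eq:cohomology}, for $i>c$ the space $\Tor_i(N(\eta)_T,\kk)$ has the basis
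\begin{equation}\label{eq:basis}
z^v\varepsilon_S,\quad\text{where }|S|=i+r\text{ and }0<v_l<e(i+r)-c\text{ for all }l.
\end{equation}
The element $z^v\varepsilon_S$ has degree $|v|+b(i+r)$.

\subsection{Maps defined by operators}
The module in Proposition~\ref{prop:module} will be the kernel of a map between two of the modules $N(\eta)$.

\begin{proof}[Proof of Proposition~\ref{prop:module}]
We define a function on $\ZZ^r$ by
\[\tilde p(v)=p(v_1-1,\dots,v_{r-1}-1)^2+(v_r-1)^2.\]
It has no zeros with $v_r\le0$, and it has $\kappa(k-r)$ zeros with positive entries and $|v|=k$. Let $D$ be the $R_T$-linear operator on $R_T[z_1^{\pm1},\dots,z_r^{\pm1}]$ given by $D(z^v)=\tilde p(v)z^v$. It is a polynomial, say of degree $\le q$, in the Euler operators $z_l\,\partial/\partial z_l$ and the substitutions $z_l\mapsto2z_l$. We apply Section~\ref{subsec:koszul} to
\[\eta(t)=\prod_{k=0}^q(1-2^kt)^{E+q}\qquad\text{and}\qquad\eta'(t)=(1-t)^E,\]
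using $c=(r+2)\deg\eta$ in both cases. We write $h,\mc K_\bullet$ and $h',\mc K'_\bullet$ for the resulting objects, and we set $h_S=\prod_{t\in S}h(x_t)$ and $h'_S=\prod_{t\in S}h'(x_t)$.

Let $G=\prod_{t\in S}\prod_l(1-x_t/z_l)$. Any substitution $z_l\mapsto2^{k_l}z_l$ with $0\le k_l\le q$ sends $h_S$ to a multiple of $G^{E+q}$. A derivative of order $\le q$ of such a multiple is divisible by $G^E=h'_S$. We can therefore define, for every Laurent polynomial $\phi$,
\[\Psi(\phi\,\varepsilon_S)=\frac{D(\phi\,h_S)}{h'_S}\,\varepsilon_S.\]
The map $\Psi$ respects the conditions on exponents which define the \v Cech complexes. Indeed, multiplication by $h_S$ takes local sections of $\mc L(c-|S|\deg\eta)$ to local sections of $\mc L(c)$, and $D$ preserves these because it is diagonal on monomials. Exact division by $h'_S$ then keeps the largest exponent of $z_l$, and raises the smallest by $E|S|$. The map $\Psi$ also commutes with the Koszul differentials, since both composites send $\phi\,\varepsilon_S$ to
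\[\sum_{t\in S}\pm\,x_t^b\,\frac{D(\phi\,h_S)}{h'_{S\setminus\{t\}}}\,\varepsilon_{S\setminus\{t\}}.\]
It is $R_T$-linear, degree-preserving and functorial in $T$, so it induces a map of symmetric modules $\psi:N(\eta)\to N(\eta')$. On the generators $H^0(\mc L(c))$ this map is $D$, which is invertible there because $v_r\le0$. Hence $\psi$ is surjective. We let $N$ be its kernel.

We have $h_S\equiv h'_S\equiv1$ modulo the variables $x_t$. In the bases \eqref{eq:basis}, the map induced by $\psi$ on $\Tor_i$ therefore sends $z^v\varepsilon_S$ to $\tilde p(v)z^v\varepsilon_S$ if all $v_l<E(i+r)-c$, and to zero otherwise. If $i>c$ and $z^v\varepsilon_S$ has degree $j\le Ei$, then
\[|v|\le Ei-b(i+r)<E(i+r)-c.\]
In these degrees the two $\Tor$ groups thus have the same basis, and the map between them is diagonal. Its kernel and cokernel both have dimension $\binom{|T|}{i+r}\kappa\big(j-b(i+r)-r\big)$. The group $\Tor_i(N_T,\kk)_j$ is an extension of the kernel on $\Tor_i$ by the cokernel on $\Tor_{i+1}$, and the formula follows.
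\end{proof}

\subsection{Proofs of the universality statements}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Betti numbers are unchanged by field extensions, so we may assume that $\kk=\QQ$. For each $1\le b\le s$, we apply Proposition~\ref{prop:module} to an equation defining $K_b$, with $E+1$ in place of $E$. We get a module $N^b$ and an integer $r_b$. We then apply Theorem~\ref{thm:embed} to $N^1\oplus\dots\oplus N^s$.

If $j<Ei$ and $i$ is large, then $j-q-\delta\le(E+1)(i-q)$ for all $0\le q\le m$, so the two formulas can be combined. If moreover $n-i$ is large, then all the binomial coefficients in them are positive. It follows that $\beta_{i,j}(R_n/I_n)\ne0$ if and only if $j-bi\in K_b+F_b$ for some $b$, where
\[F_b=\{\delta+r_b+b(r_b+\epsilon)-(b-1)q\mid\epsilon\in\{0,1\},\ 0\le q\le m\}.\]
For $b=1$ this set consists of two consecutive integers.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wild}]
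(i) We consider the set
\[K=\{q\cdot2^{m^2}\mid q\ge1\text{ and }2^q\text{ occurs in the binary expansion of }m\}.\]
An integer $k$ is in $K$ if and only if there exist $m,q,w,u,v,v',t\in\NN$ with sum $k$ such that
\[k=q2^w,\qquad w=m^2,\qquad m=2^{q+1}u+2^q+v,\qquad v+v'+1=2^q.\]
Indeed, these equations give $k\ge m\ge1$, so they force $q\ge1$. Conversely, if $k\in K$ then $m\ge2$, and the first six unknowns have sum at most $m^2+4m\le2^{m^2}\le k$, so $t$ can take up the difference. Replacing $k$ by the sum of the unknowns and adding the squares of the equations shows that $K$ is an exponential set. We apply Theorem~\ref{thm:universal} with $s=1$, $K_1=K$ and $E=2$.

Given $Z$ and an integer $Q\ge1$, let $A$ be the set of $q\in[Q]$ for which $q/Q$ is within $1/Q$ of $Z$. We set
\[m=2^{2Q}+\sum_{q\in A}2^q\qquad\text{and}\qquad n=Q\cdot2^{m^2}.\]
The elements of $K$ that come from values smaller than $m$ are at most $m2^{(m-1)^2}$, which is $o(n)$ as $Q\to\infty$. Those that come from larger values are at least $2n$. Those that come from $m$ itself are $2n$ and the numbers $nq/Q$ with $q\in A$. Hence $\frac1n(K\cap[0,2n))$ converges to $Z$.

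By compactness, the sets $\frac1n\mc B_n$ converge along a subsequence of these $n$. By Theorem~\ref{thm:main}(i), the columns with $i<C$ or $i>n-C$ do not affect the limit. Theorem~\ref{thm:universal} then shows that the limit meets the triangle in the required set.

(ii) Given a polynomial $p$ with integer coefficients, we apply Theorem~\ref{thm:universal} with $s=1$, $K_1=K(p)$ and $E=2$. The resulting chain has $a=1$ if and only if $p$ has a zero in non-negative integers. No algorithm decides the latter condition \cite{Mat}, so it suffices to check that generators of the chain can be computed from $p$.

By \eqref{eq:presentation}, and because $\Psi$ is bijective on $H^0(\mc K_0)$, the module $N$ is the cokernel of the explicit map $H^0(\mc K_1)\oplus H^0(\mc K'_2)\to H^0(\mc K'_1)$. This is a finite presentation with generators $u_\nu$ of width $1$. The polynomials $f_\nu$ in the proof of Theorem~\ref{thm:embed} can be taken to be products of variables and of the linear and quadratic forms found in Step~1. The kernel $I$ is generated by the $x_kf_\nu$ with $k\le m$, together with the polynomials obtained by substituting the $f_\nu$ for the $u_\nu$ in the relations of $N$.
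\end{proof}

Corollary~\ref{cor:wild}(i) accounts for all the possibilities between the slopes $1$ and $2$. Indeed, by \eqref{eq:wedge} and Proposition~\ref{prop:tower}(d), the part of any limit shape in that triangle is a union of rows, and it contains the row $y=x$ if it is non-empty. For higher slopes we do not have such a classification. Our arguments also depend on the semisimplicity of $\kk\sym_n$, and we close by asking about both points.

\begin{question}
Which closed sets satisfying the conclusions of Corollary~\ref{cor:holes} are limit shapes of symmetric chains? Do parts (i) and (ii) of Theorem~\ref{thm:main} hold in positive characteristic?
\end{question}

\end{document}
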